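\documentclass[12pt]{amsart}
\usepackage{geometry, amssymb}
\title[Main conjectures from the BSD formula]{Main conjectures from the Birch and Swinnerton-Dyer formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zb}{\overline{\mathbb{Z}}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Reg}{Reg}

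\begin{document}

\maketitle
\tableofcontents

\section{Introduction} Let $p\geq 5$ be a prime and let $E$ be an elliptic curve over a number field $F$, with good ordinary reduction above $p$. Main conjectures for $E$, commutative or not, assert that a $p$-adic $L$-function is a characteristic element of a Selmer group. They are known to follow from the \emph{equivariant} refinement of the conjecture of Birch and Swinnerton-Dyer (see Kato \cite{Kato93}, Huber--Kings \cite{HK} and Fukaya--Kato \cite{FK}). The classical conjecture looks much weaker. It gives only the valuations of the $p$-adic $L$-function at characters of finite order. These determine its $\lambda$ and $\mu$ invariants but not its zeros, and so formulas of this kind have been used only to turn a known divisibility into an equality.

In this paper we show that no divisibility need be known. Let $E$ be modular and satisfy the hypotheses (H1)--(H3) below. We prove that \emph{the $p$-part of the classical Birch and Swinnerton-Dyer conjecture over the cyclic $p$-extensions of $F$ implies the main conjecture for every $\Zp^r$-extension of $F$}, including the $\mu$-invariant. It also implies that the modular symbol elements lie in the Fitting ideals of Selmer groups, in the manner predicted by Mazur and Tate \cite{MT} (theorem \ref{thmB}). The field $F$ is arbitrary. Using Kakde's description of $K_1$ of Iwasawa algebras \cite{Kakde10, Kakde13}, we deduce that in one dimensional pro-$p$ extensions with $\mu=0$ the classical conjecture reduces the main conjecture of Coates, Fukaya, Kato, Sujatha and Venjakob \cite{CFKSV} to the existence of the noncommutative $p$-adic $L$-function (theorem \ref{thmC}). Both results come from an unconditional rigidity theorem: a norm compatible family of group ring elements whose values are divisible by the orders of Selmer groups, up to a bounded error, lies in the Fitting ideal with no error (theorem \ref{thmA}).

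Theorems \ref{thmB} and \ref{thmC} are implications, and we prove no new case of the Birch and Swinnerton-Dyer conjecture. They concern extensions ramified only above $p$ and at primes $v$ with $E(F_v)[p]=0$. The cyclotomic main conjecture is known over $\mathbb{Q}$ (Kato \cite{Kato04}, Skinner--Urban \cite{SU}, Burungale--Castella--Skinner \cite{BCS}), and Wan \cite{Wan} has proved a divisibility over totally real fields unramified at $p$. Over a general number field neither divisibility seems to be available.

We use neither Eisenstein congruences nor an Euler system of cohomology classes. We move a zero of the algebraic $p$-adic $L$-function to characters of finite order by twisting with tamely ramified characters. The obstacle is that valuations at such characters do not change under the automorphisms $g\mapsto g^u$ of a group ring, although zeros do. We break this symmetry with Euler factors. The skew-Hermitian matrices of section \ref{secmatrix} and the transverse local condition come from Mazur and Rubin \cite{MR04, MR05}. Cancelling uncontrolled terms by choosing among many auxiliary primes is an idea found in Shafarevich's work on solvable groups \cite[\S 9.6]{NSW}, in Khare--Larsen--Ramakrishna \cite{KLR} and in Smith \cite{Smith}. The last step of the proof is a patching argument in the style of Taylor and Wiles \cite{TW}.

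\subsection{The set up} Let $T$ be the $p$-adic Tate module of $E$ and $\rho:G_F\to GL_2(\Zp)$ the representation on it. Let $\Sigma$ consist of the primes above $p$ and the primes of bad reduction. We call a prime $v\nmid p$ \emph{neutral} if $E(F_v)[p]=0$. Then all the groups $H^i(F_v,E[p])$ vanish. We assume throughout that

\smallskip
\noindent (H1) $G_F\to GL_2(\Fp)$ is surjective. \\
(H2) At each $v\mid p$ the reduction is good and ordinary, and has no rational point of order $p$. \\
(H3) The primes of bad reduction are neutral.
\smallskip

\noindent If $E$ has no complex multiplication, (H1) and (H3) exclude only finitely many $p$. All three pass to subfields of Galois $p$-extensions of $F$. By (H1) we have $\mu_p\not\subset F$, and the image of $\rho$ contains the perfect group $SL_2(\Zp)$ \cite[IV.3.4]{Serre}. For $v\mid p$ we write $T_v^-=T/T_v^+$ for the unramified quotient of rank one.

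We fix an isomorphism $\mathbb{C}\cong\overline{\mathbb{Q}}_p$ and normalise the valuation by $\ord(p)=1$. The letter $O$ denotes the ring of integers in a finite extension of $\Qp$, and $\m_R$ or $\m$ the maximal ideal of a local ring $R$. \emph{Roots of unity and characters of finite order always have $p$-power order.}

\subsection{Selmer groups} Let $S\supset\Sigma$ be a finite set of primes. Let $\cG_S$ be the Galois group of the maximal abelian pro-$p$ extension of $F$ unramified outside $S$, and put $\Lambda_S=\Zp[[\cG_S]]$. For a discrete $\Lambda_S$-module $A$ define
\[
\Sel_S(A)=\ker\Big(H^1(G_{F,S},T\otimes A)\to\bigoplus_{v\mid p}H^1(F_v,T_v^-\otimes A)\Big).
\]
By (H1) and (H2) this functor is left exact. Hence $\Sel_S(A)=\Hom_{\Lambda_S}(X_S,A)$, where $X_S=\Sel_S(\Lambda_S^\vee)^\vee$ and $\vee$ denotes the Pontryagin dual. For a character $\chi:\cG_S\to O^\times$ of finite order put
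\[
\ell_S(\chi)=\ord\Fitt_O(X_S\otimes_{\chi}O)\in\mathbb{Q}_{\geq0}\cup\{\infty\}.
\]

Over any abelian $p$-extension of $F$, the condition we have imposed above $p$ is the Kummer condition. Indeed, with coefficients $E[p^k]$ the first contains the second by (H2), and both are their own annihilators. We call $S$ \emph{neutral} if its primes not above $p$ are neutral. In that case $X_S$ is the dual of the classical $p^\infty$-Selmer group over the field with group $\cG_S$, and its coinvariants are the dual Selmer groups over the subfields. (The usual Galois action differs from ours by $g\mapsto g^{-1}$. By proposition \ref{propmatrix} this does not change the Fitting ideal.)

\begin{definition} An \emph{Euler system of rank zero} for $E$ is a family $\theta_S\in\Lambda_S$, indexed by all finite $S\supset\Sigma$, such that for $q\notin S$ the image of $\theta_{S\cup\{q\}}$ in $\Lambda_S$ is
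\[
(1-a_q\,\mathrm{N}q^{-1}\sigma_q+\mathrm{N}q^{-1}\sigma_q^2)\,\theta_S .
\]
Here $\sigma_q$ is a Frobenius element and $a_q=\tr\rho(\sigma_q)$.
\end{definition}

\subsection{Three elementary lemmas} A polynomial is \emph{quasi-symmetric} if the coefficient of $Y_{i_1}^{a_1}\cdots Y_{i_t}^{a_t}$, for $i_1<\dots<i_t$ and $a_j>0$, depends only on $(a_1,\dots,a_t)$. A \emph{word} is a finite sequence, and words are multiplied by juxtaposition. The value of a polynomial at a word is taken after filling the remaining variables with zeros.

\begin{lemma} \label{ramsey} Let $D$ be a finite $\Zp$-algebra and let $d,s\geq 1$. \\
1) For every $k$ there is an $L$ such that any $s$ polynomials over $D$ of degree $<d$ in $L$ variables become simultaneously quasi-symmetric when all but $k$ suitable variables are set to zero. \\
2) If $e$ is large in terms of $D$ and $d$, then $\Phi(vw^{p^e})=\Phi(v)$ for all words $v,w$ in a $D$-algebra and all quasi-symmetric $\Phi$ of degree $<d$ with enough variables.
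\end{lemma}

\noindent{\bf Proof:} For each $t<d$, colour the $t$-element sets of variables by the coefficients of the monomials with that support. Ramsey's theorem gives 1). In $\Phi(vw^j)$, the monomials involving exactly $i$ given copies of $w$ contribute an amount $c_i$ which is independent of the copies and of $j$. Thus $\Phi(vw^j)=\sum_{i<d}\binom{j}{i}c_i$, which gives 2). \qed

\begin{lemma} \label{sums} Let $D$ be a finite local $\Zp$-algebra and $w:\Zp^\times\to\m_D$ a locally constant function. There are a local $D$-algebra $D'$, free of finite rank, and $\epsilon_1,\dots,\epsilon_s\in 1+\m_{D'}$ such that $w(u)=\sum_j(\epsilon_j^u-1)$ for all $u$.
\end{lemma}

\noindent{\bf Proof:} Put $Y=t/(1-t)$ and let $Q$ lie in the multiplicative group $1+Y\m_D[Y]$. For $s\geq\deg Q$ we can factor $(1-t)^sQ=\prod_{j=1}^s(1-\epsilon_jt)$ over a splitting algebra $D'$. The $\epsilon_j-1$ are nilpotent, so $D'$ is local. The coefficient of $t^u$ in $-t\frac{d}{dt}\log Q$ is $w_Q(u)=\sum_j(\epsilon_j^u-1)$, and $Q\mapsto w_Q$ is a homomorphism. For $Q=1+aY^j$ with $a\in\m_D^i$ we have
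\[
w_Q(u)\equiv -au\binom{u-1}{j-1}\pmod{\m_D^{i+1}}.
\]
By Mahler's theorem the functions $u\binom{u-1}{j-1}$ span the locally constant functions $\Zp^\times\to\Fp$. Induction on $i$ shows that every $w$ is some $w_Q$. \qed

\begin{lemma} \label{vanishing} Suppose that a power series $\Phi\in O[[\eta_1-1,\dots,\eta_k-1]]$ vanishes at all $k$-tuples of roots of unity with sum zero. Let $D$ be a finite local $O$-algebra, and let $g_i\in1+\m_D$ satisfy $\sum_{i=1}^kg_i^u=0$ for all $u\in\Zp^\times$. Then $\Phi$ vanishes at $\eta=g$.
\end{lemma}

\noindent{\bf Proof:} Note that $p\mid k$. Let $e_j$ be the elementary symmetric functions. Newton's identities give $e_j(g)=0$ for $p\nmid j$. So it suffices to show that $\Phi$ is zero in $B=O[[\eta-1]]/(e_j:p\nmid j)$. This ring is free of finite rank over the ring of power series in the $e_j-\binom kj$ with $p\mid j$. It is the splitting algebra of the generic polynomial in $X^p$, which is separable. Hence $B$ embeds in the product of its geometric generic points. These are obtained by taking the $\eta_i$ to be the elements $\zeta t_b$ in some order, where $\zeta\in\mu_p$ and $t_1-1,\dots,t_{k/p}-1$ are variables. Each such substitution turns $\Phi$ into a power series which vanishes whenever all $t_b$ are roots of unity. Such a series is zero. \qed

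\section{The algebraic side}

We identify $\Zp^\times$ with $\Gal(\Qp(\mu_{p^\infty})/\Qp)$.

\begin{definition} A \emph{cyclotomic order} is a local $\Zp$-order $R$ in a finite product of finite extensions of $\Qp$ inside $\Qp(\mu_{p^\infty})$, which is stable under the diagonal action of $\Zp^\times$. We write this action as $r\mapsto[u]r$ and put $\bar r=[-1]r$. A \emph{point} of $R$ is a $\Zp$-algebra homomorphism $z:R\to\Zb$.
\end{definition}

Group rings of finite abelian $p$-groups are cyclotomic orders, with $[u]g=g^u$. So are tensor products of cyclotomic orders. For a matrix $M$ over a ring with involution we put $M^*=\bar M^t$. It is Hermitian if $M^*=M$ and skew-Hermitian if $M^*=-M$.

\begin{definition} An element $f\in\m_R$ with $\bar f=-f$ is \emph{admissible of type $(\gamma,g)$} if $\gamma\in SL_2(\Zp)$ is not the identity modulo $p$, $g\in R$ is a root of unity, $P=g+g^{-1}-\tr\gamma$ is not a zero divisor, and
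\[
Pf=\delta-\delta^{-1}\quad\text{for a root of unity }\delta\in R.
\]
The type $(-1,1)$, for which $P=4$, is called \emph{neutral}.
\end{definition}

Later $g$ and $\delta$ will be the values of a character on Frobenius and on inertia at an auxiliary prime, and $gP$ will approximate the Euler factor there.

\subsection{The algebraic theorem}

\begin{theorem} \label{algebraic} Let $G$ be a finite abelian $p$-group and $x:\Zp[G]\to\Zb/p^N$ a homomorphism. Let $M_0$ be a skew-Hermitian $n\times n$ matrix with entries in the maximal ideal of $\Zp[G]$, such that $x(M_0)$ kills a unimodular row vector. Then there are a cyclotomic order $R$ generated by its group $\Delta$ of roots of unity, a homomorphism $G\to\Delta$, admissible elements $f_1,\dots,f_s$ of $R$ and an integer $r\leq s$ with the following properties. Put $I=(f_1,\dots,f_s)$ and $I'=(f_{r+1},\dots,f_s)$. \\
A1. The $f_j$ with $j>r$ have neutral type, and $p^N\in I'$. \\
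A2. For $j\leq r$ we have $f_j^2\in(f_{j+1},\dots,f_s)$. \\
A3. $M_0$ is congruent modulo $I$ to a skew-Hermitian $M_1\in M_n(R)$ with $\det M_1=0$. \\
A4. The inverse image of $I$ in $\Zp[G]$ is contained in $\ker x$.
\end{theorem}

For a homomorphism $x$ from a cyclotomic order to a ring $D$, we write $\xi(r)$ for the locally constant function $u\mapsto x([u]r)$ on $\Zp^\times$. The next lemma is the one which distinguishes $u=\pm1$ from the other values of $u$.

\begin{lemma} \label{bump} Let $\nu$ be a positive rational number which is not an integer, and let $e>\nu+1$ be an integer. There are a cyclotomic order $R$, a homomorphism $x:R\to\Zb/p^N$ and an element $f\in R$, all of whose conjugates $[b]f$ are admissible, such that $\xi(f)(u)$ is the class of an element of valuation
\[
\max\big(\nu,\ e-1-\ord(u^2-1)\big).
\]
\end{lemma}

\noindent{\bf Proof:} Put $\lambda=1+p$ and
\[
f(h)=\frac{h^{p^e}-h^{-p^e}}{h+h^{-1}-\lambda-\lambda^{-1}} .
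\]
The denominator is $h^{-1}(h-\lambda)(h-\lambda^{-1})$. Let $\mathcal{R}$ be the $\Zp$-algebra of rational functions generated by $h^{\pm1}$ and the $f(h^b)$, for integers $b$ prime to $p$. At every root of unity $f$ has positive valuation. Hence restricting $\mathcal{R}$ to $\mu_{p^m}$ gives a cyclotomic order $R_m$. In it $[b]f$ is admissible of type $(\gamma,h^b)$, where $\gamma$ is the companion matrix of $(X-\lambda)(X-\lambda^{-1})$.

Choose $h_0\in\Zb$ with $\ord(h_0-\lambda)=e-\nu$. Then $\ord(h_0^u-\lambda^{\pm1})=\min(e-\nu,1+\ord(u\mp1))$, and so $f(h_0^u)$ has the stated valuation. It remains to show that evaluation at $h_0$ modulo $p^N$ factors through $R_m$ when $m$ is large.

Let $\Omega$ be the set of $h\in\mathbb{C}_p$ with $\ord(h-1)>0$ and $\ord(h-\lambda^a)\leq e$ for all $a\in\Zp^\times$. It contains $h_0$ and is stable under $h\mapsto h^b$. We have $|f|\leq1$ on $\Omega$. Indeed, if $\ord(h-1)<1$, the denominator has valuation $2\ord(h-1)\leq\ord(h^p-1)$. Otherwise the numerator has valuation at least $e+1$ and the denominator at most $e+1$. Thus every element of $\mathcal{R}$ is bounded by $1$ on $\Omega$.

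Let $\Pi(h)=\prod_a(h-\lambda^a)$, where $a$ runs over representatives of $(\Z/p^{e-1})^\times$ which include $1$. At the Gauss points of all the discs $\ord(h-\lambda^a)\geq e$ the polynomial $\Pi$ has one and the same valuation $\kappa$, whereas $\ord\Pi(h_0)\leq\kappa-\nu$. At these Gauss points and at $h_0$ we have $\ord(h^{p^m}-1)=m+1$. Suppose that $\Phi\in\mathcal{R}$ vanishes on $\mu_{p^m}$. Put $k=\lceil (m+1)/\kappa\rceil$ and
\[
\Psi=\Phi\,\Pi^k/(h^{p^m}-1).
\]
Then $\Psi$ has no pole in $\Omega$. The boundary of the affinoid $\Omega\cap\{\ord(h-1)\geq\varepsilon\}$ consists of the above Gauss points, where $\ord\Psi\geq0$, and the outer Gauss point, where $\ord\Psi\geq-p^m\varepsilon$. Apply the maximum principle and let $\varepsilon$ tend to $0$. We get $\ord\Psi(h_0)\geq0$, whence
\[
\ord\Phi(h_0)\geq m+1-k(\kappa-\nu)\geq k\nu-\kappa .
\]
This exceeds $N$ for large $m$. \qed

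\begin{lemma} \label{pure} Let $\mathfrak{a}$ be an open ideal of a cyclotomic order $R$. There is an equivariant homomorphism from $R$ to a cyclotomic order $R'$ generated by roots of unity, such that the inverse image of $\mathfrak{a}R'$ is $\mathfrak{a}$.
\end{lemma}

\noindent{\bf Proof:} The elements $f\in\m_R$ with $z(f)\in\Z[\mu_{p^\infty}]$ for all points $z$ are dense in $\m_R$. For one such $f$ we shall construct an $R'$ with the stated property of $\mathfrak{a}$, generated over $R$ by roots of unity $\delta_j$ with $f\equiv\sum(\delta_j-1)$ modulo $p$. Repeating this for generators of $\m_R$ proves the lemma, by Nakayama's lemma.

Choose $N'$ so that $\mathfrak{a}$ contains every $r\in R$ with $\ord z(r)\geq N'$ for all $z$. By lemma \ref{sums} there are a free local $R/p^{N'}$-algebra $D'$ and a word $\epsilon$ in $1+\m_{D'}$ with $\sum(\epsilon_j^u-1)=[u]f$. Appending letters $1$, we may assume that its length $s$ is divisible by $p^{N'}$. Then $\sum\epsilon_j^u=[u]f$. For each $z$ choose a word $w_z$ of roots of unity with sum $z(f)$. Its length is divisible by $p$. Appending copies of $\mu_p$, we may assume that all $w_z$ have the same length $l$. Let $O$ contain their letters and all $z(R)$, and put $D_z=D'\otimes_{R,z}O$. Choose $d$ with $\m_{D_z}^d=0$ for all $z$. Take $e\geq N'$ as in lemma \ref{ramsey}(2), and put $k=s+p^el$.

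Let $L$ be large and put $B=R[[\delta_1-1,\dots,\delta_L-1]]$. Let $Z$ be the set of pairs $(z,\delta)$ in which $\delta$ is a tuple of roots of unity with
\[
z(f)=k+\sum_j(\delta_j-1).
\]
Let $J\subset B$ be the ideal of functions vanishing on $Z$. We claim that $(\mathfrak{a}B+J)\cap R=\mathfrak{a}$. Let $a_i$ be fixed generators of $\mathfrak{a}$, and suppose that $r=\sum a_i\Phi_i+\Phi$ with $r\in R$ and $\Phi\in J$. By lemma \ref{ramsey}(1) we can set all but $k$ of the $\delta_j$ equal to $1$ so that the $\Phi_i$ become quasi-symmetric in the $\delta_j-1$, modulo $p^{N'}$ and terms of degree $\geq d$.

Over $z$, the series $\Phi$ vanishes at $vw_z$ for every word $v$ of $k-l$ roots of unity with sum zero. The $u$-th powers of the letters of $\epsilon w_z^{p^e-1}$ have sum $p^ez([u]f)=0$ in $D_z$. So lemma \ref{vanishing} gives $\Phi(\epsilon w_z^{p^e})=0$ in $D_z$. On the other hand $\Phi_i(\epsilon w_z^{p^e})=\Phi_i(\epsilon,1,\dots,1)$ by lemma \ref{ramsey}(2). Hence the element $r-\sum a_i\Phi_i(\epsilon,1,\dots,1)$ of $D'$ vanishes in every $D_z$. Its coordinates in a basis of $D'$ therefore lie in $\mathfrak{a}$. Taking a basis which contains $1$, we find that $r\in\mathfrak{a}$. This proves the claim.

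By compactness the claim remains true when $J$ is replaced by the ideal $J'$ of a large finite Galois stable subset of $Z$. Take $R'=B/J'$. \qed

\begin{lemma} \label{stable} Let $R$ be a cyclotomic order generated by roots of unity, and $\mathfrak{b}$ a proper open ideal stable under $\Zp^\times$. There is an equivariant homomorphism from $R$ to a cyclotomic order $R'$ generated by roots of unity, and an ideal $I'$ of $R'$ generated by admissible elements of neutral type, such that $R'/I'=R/\mathfrak{b}$.
\end{lemma}

\noindent{\bf Proof:} Sums of roots of unity are dense in $R$, so finitely many of them generate $\mathfrak{b}$. Let $g_1+\dots+g_k$ be one of these generators. Then $\sum g_i^u\in\mathfrak{b}$ for all $u$. By lemma \ref{vanishing} and compactness, there is a finite Galois stable set of $k$-tuples of roots of unity with sum zero whose ideal $J\subset\Zp[[\eta-1]]$ is mapped into $\mathfrak{b}$ by $\eta\mapsto g$. Note that $\sum\eta_i\in J$. Let $R'$ be the tensor product of $R$ with the orders $\Zp[[\eta-1]]/J$, one for each generator. Let $I'$ be generated by the elements $(\delta-\delta^{-1})/4$ with $\delta=\eta_i/g_i$. Dividing by $I'$ sets $\eta=g$, so $R'/I'=R/\mathfrak{b}$. \qed

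\medskip
\noindent{\bf Proof of theorem \ref{algebraic}:} One row of $x(M_0)$ is a linear combination of the others. So $x(M_0)=UV$, where $U$ has size $n\times(n-1)$ and the entries of $V$ lie in the maximal ideal. For $\pi\in\Zb$ of small positive valuation we rewrite this as $(\pi U)\cdot\pi\cdot(\pi^{-2}V)$, with all entries in the maximal ideal. Let $\mathcal{C}$ be the set of locally constant functions from $\Zp^\times$ to the maximal ideal of $\Zb/p^N$, with the involution $u\mapsto-u$. Choose $c\geq1$ such that $p^c$ kills $G$, and put $\mathfrak{U}=1+p^c\Zp$. Define two matrices $\tilde U$ and $\tilde D$ over $\mathcal{C}$. The first is $\pi U$ on $\mathfrak{U}$, $(\pi^{-2}V)^t$ on $-\mathfrak{U}$ and $0$ elsewhere. The second is the scalar $\pi$ on $\mathfrak{U}$ and $0$ elsewhere. Then
\begin{equation} \label{error}
\xi(M_0)-\tilde U(\tilde D-\tilde D^*)\tilde U^*
\end{equation}
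vanishes on $\mathfrak{U}$. Being skew-Hermitian, it also vanishes on $-\mathfrak{U}$.

Choose non-integral rational numbers $0<\nu_1<\dots<\nu_t<N$ with $\nu_{i+1}<2\nu_i$ and $2\nu_t\geq N$, such that the values of the entries of (\ref{error}) have valuation $>\nu_1$. For each $i$ apply lemma \ref{bump} with $\nu=\nu_i$ and $e>N+c$. Let $\mathcal{F}_i$ be the finite set of conjugates $[b]f$ with $b\notin\pm\mathfrak{U}$. The functions in $\xi(\mathcal{F}_i)$ vanish on $\pm\mathfrak{U}$ and have valuation $\geq\nu_i$ everywhere. At each $u\notin\pm\mathfrak{U}$ one of them has valuation exactly $\nu_i$. So every function which vanishes on $\pm\mathfrak{U}$ and has valuation $>\nu_i$ is a $\mathcal{C}$-linear combination of $\xi(\mathcal{F}_i)$. For $i=1$ this applies to the entries of (\ref{error}). For $i>1$ it applies to the squares of the functions in $\xi(\mathcal{F}_{i-1})$. The functions in $\xi(\mathcal{F}_t)$ have square zero.

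Let $R_1$ be the tensor product of $\Zp[G]$ with these $t$ orders, and let $x:R_1\to O/p^N$ be the product homomorphism, for a large $O$. Only finitely many functions $w\in\mathcal{C}$ have occurred as coefficients or as entries of $\tilde U$ and $\tilde D$. By lemma \ref{sums} we can write each as $\sum(\epsilon_j^u-1)$ in a finite local ring $D'\supset O/p^N$. Adjoin a cyclic group for each $\epsilon_j$. This gives a group ring $R_2$ over $R_1$ and an extension $x:R_2\to D'$ for which all these $w$ lie in the image of $\xi$. Lift $\tilde U$ and $\tilde D$ to $R_2$ and put $M_1=\tilde U(\tilde D-\tilde D^*)\tilde U^*$. Its determinant is zero because $\tilde U$ has $n-1$ columns.

Let $f_1,\dots,f_r$ list $\mathcal{F}_1,\dots,\mathcal{F}_t$ in this order. Put $\mathfrak{a}=\ker x$ and $\mathfrak{b}=\ker\xi$ in $R_2$. Then $\mathfrak{b}$ is stable under $\Zp^\times$ and contains $p^N$, and $\mathfrak{a}$ contains $\mathfrak{b}$ and $f_1,\dots,f_r$. We have shown that A2 and A3 hold with $\mathfrak{b}$ in place of $I'$. Apply lemma \ref{pure} to $(R_2,\mathfrak{a})$ to get $R_3$. Then apply lemma \ref{stable} to $(R_3,\mathfrak{b}R_3)$ to get $R$ and $I'$. Now A1, A2 and A3 hold. The ideal $I$ dies in the quotient $R_3/\mathfrak{a}R_3$ of $R$, and $R_2/\mathfrak{a}$ embeds in this quotient. This gives A4. \qed

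\section{Definition of the Selmer matrix} \label{secmatrix}

In this section and the next we fix an integer $d\geq1$, a neutral set $S$ and a homomorphism $\varphi:\cG_S\to\Delta$ to a finite abelian $p$-group. We put $n=\dim\Sel_S(\Fp)$. This is the dimension of the $p$-Selmer group of $E$ over $F$, and we suppose that $n\geq1$.

\begin{definition} A \emph{coefficient ring} is a finite local ring $R$ with residue field $\Fp$ and an involution, such that $p^d$ kills $R$ and $1+\m$. We put $U(R)=\{g\in1+\m:g\bar g=1\}$.
\end{definition}

The condition on $p^d$ holds if $\m^d=0$, and it passes from $R$ to $R[Y]/(Y^2)$. Variables which we adjoin always satisfy $\bar Y=-Y$. The map $\delta\mapsto\delta-\delta^{-1}$ is a bijection from $U(R)$ to $\{f\in\m:\bar f=-f\}$.

\subsection{Auxiliary primes} A \emph{type} is now a pair $(\gamma,g)$, where $\gamma\in SL_2(\Zp)$ is not the identity modulo $p$, and $g$ lies in the subgroup of $\Delta$ generated by the inertia groups at primes not above $p$. A prime $q\notin S$, with a chosen Frobenius element $\sigma_q$, \emph{has this type} if $\rho(\sigma_q)\equiv\gamma$ modulo $p^{3d}$ and $\varphi(\sigma_q)=g$. Then $\mathrm{N}q\equiv1$ modulo $p^{3d}$. We fix a primitive $p^{3d}$-th root of unity $\zeta$, and take a generator $\tau_q$ of the $p$-part of tame inertia which corresponds to $\zeta$. Primes of type $(-1,1)$ are neutral.

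Let $\cH\subset G_F$ be the subgroup fixing all $p$-power roots of all elements of $F$. Let $\cH_0\subset\cH$ be the subgroup acting trivially on $T$ and on $F^{ab}$.

\begin{lemma} \label{cheb} 1) For every type $(\gamma,g)$ there is a $\sigma\in\cH$ with $\rho(\sigma)=\gamma$ and $\varphi(\sigma)=g$, whose image in $G_F^{ab}$ is a product of inertia elements at primes of $S$. \\
2) Let $R$ be a coefficient ring generated by the values of a character $x:G_F\to U(R)$. Let $c_1,\dots,c_n$ be cocycles in $T\otimes R(x)$ whose classes in $H^1(F,E[p])$ are independent. Then $(c_i):\cH_0\to(T\otimes R)^n$ is a surjective homomorphism. \\
3) Let $\sigma\in\cH$, let $S'$ be a finite set of primes and $F'/F$ a finite Galois extension. There are a prime $q\notin S'$, unramified in $F'$ and with $\sigma_q=\sigma$ on $F'$, and a character $\psi_q:G_F\to\Z/p^{3d}$ with $\psi_q(\tau_q)=1$ and $\psi_q(\sigma_q)=0$, which is unramified outside $q$ and locally trivial at $S'$.
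\end{lemma}

\noindent{\bf Proof:} Since $G_F/\cH$ is metabelian, both $\cH$ and its closed commutator subgroup map onto $SL_2(\Zp)$. Since $\mu_p\not\subset F$, the largest abelian extension of $F$ fixed by $\cH$ is $F(\mu_{p^\infty})$. This field is unramified outside $p$, and 1) follows.

The map in 2) is $G_F$-equivariant. Its image is therefore stable under $M_2(\Zp)$, hence under the values of $x$, and hence under $M_2(R)$. If the image is proper, some non-trivial combination of the residual cocycles vanishes on $\cH_0$. But the commutator subgroup of $\cH$ contains an element with $\rho=-1$, and this element is central in $G_F/\cH_0$. So $H^1(G_F/\cH_0,E[p])=0$, a contradiction.

For 3), enlarge $S'$ so that the ring of $S'$-integers is principal. Enlarge $F'$ to contain the $p^{3d}$-th roots of the $S'$-units, and choose $q$ by Chebotarev's theorem. The $S'$-units are $p^{3d}$-th powers modulo $q$, so class field theory gives $\psi_q$. Finally multiply $\sigma_q$ by a power of $\tau_q$. \qed

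\medskip
By the lemma we can fix primes $w_1,\dots,w_n$ of type $\big(\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right),1\big)$ such that $\Sel_S(\Fp)$ maps isomorphically to $\bigoplus_iH^1_{ur}(F_{w_i},E[p])$. Let $W$ be the set of these primes.

\begin{definition} A \emph{datum} over a coefficient ring $R$ consists of a homomorphism $\Delta\to U(R)$, elements $u_1,\dots,u_n\in U(R)$, and a finite set $Q$ of primes outside $S\cup W$. Each $q\in Q$ is given with a type $(\gamma_q,g_q)$, a \emph{parameter} $f_q\in\m$ with $\bar f_q=-f_q$, and a character $\psi_q$ as in lemma \ref{cheb} which is locally trivial at the other primes of $S\cup W\cup Q$. We define $P_q\in R$, $\delta_q\in U(R)$ and $x:G_F\to U(R)$ by
\[
P_q=g_q+g_q^{-1}-\tr\gamma_q,\qquad \delta_q-\delta_q^{-1}=P_qf_q,\qquad x=\varphi\prod_{q\in Q}\delta_q^{\psi_q}.
\]
The datum is \emph{full} if the values of $x$ generate $R$.
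\end{definition}

Data can be pushed forward along homomorphisms of coefficient rings and lifted along surjections. Adding primes to $Q$ preserves fullness, because $\psi_q$ is totally ramified at $q$.

\subsection{Local conditions} Let $q\in Q\cup W$ and drop the index $q$. Let $z$ be a local $2$-cocycle with values in $R(1)$, which we identify with $R$ by means of $\zeta$. Suppose that $z$ factors through a tame abelian quotient in which $\tau^{p^{2d}}=1$. Evaluating the corresponding central extension on the relation $\sigma\tau\sigma^{-1}=\tau^{\mathrm{N}q}$ gives
\begin{equation} \label{inv}
\inv_q(z)=\pm\big(z(\tau,\sigma)-z(\sigma,\tau)\big),
\end{equation}
with a universal sign.

Let $A$ be a finite $R$-module, on which $G_F$ acts through $x$. Let $R$ act on $A^\vee$ through the involution, so that $T\otimes A^\vee$ is the Cartier dual of $T\otimes A$. We define subgroups $L_v(A)\subset H^1(F_v,T\otimes A)$. For $v\mid p$ we take the image of $H^1(F_v,T_v^+\otimes A)$. For $v\nmid p$ outside $Q$ we take the unramified classes. For $q\in Q$ put
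\[
\Phi=g\gamma,\qquad B=f\,\delta(1+\delta)^{-1}(\gamma^{-1}-g^{-1}).
\]
Since $(\Phi-1)(\gamma^{-1}-g^{-1})=P$, we have $(\Phi-1)B=\delta-1$. A local cocycle is the same as a pair $(c(\sigma),c(\tau))$ with $(\delta-1)c(\sigma)=(\Phi-1)c(\tau)$. The pairs $(t,Bt)$ are cocycles, and they include all coboundaries. We let $L_q(A)$ be the group of their classes.

\begin{lemma} \label{local} For every $v$, the groups $L_v(A)$ and $L_v(A^\vee)$ are exact annihilators of each other, and the functor $A\mapsto H^1(F_v,T\otimes A)/L_v(A)$ preserves injections.
\end{lemma}

\noindent{\bf Proof:} For $v\notin Q$ this is standard: one uses (H2) above $p$, and the cohomology vanishes at the other primes of $S$. For $q\in Q$ the map $c\mapsto c(\tau)-Bc(\sigma)$ identifies the quotient with $\ker(\Phi-1)=H^0(F_q,T\otimes A)$. The group $L_q(A)$ has the same order. So by the local Euler characteristic formula it suffices to check orthogonality. The adjoint of $B$ is $B^\dagger=f(1+\delta)^{-1}(g-\gamma)$, and thus $\delta B^\dagger=\Phi B$. By (\ref{inv}) the pairing of $(t,Bt)$ with $(t',Bt')$ is $\pm(\langle Bt,\delta t'\rangle-\langle t,\Phi Bt'\rangle)=0$. \qed

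\subsection{The matrix} The character $x$ is locally trivial at $w_i$. Hence
\[
H^1(F_{w_i},T\otimes A)=Ae_i\oplus Ae_i',
\]
where $e_i,e_i'\in H^1(F_{w_i},T/p^d)$ are fixed classes represented by cocycles vanishing on $\tau$ and on $\sigma$ respectively. By (\ref{inv}) both are isotropic, and we may assume that they pair to $1$. We call $Ae_i'$ the transverse condition. Given a datum, we replace $e_i,e_i'$ by $u_ie_i,u_ie_i'$. We put $T_R=T\otimes R$ and use the pairing $T_R\times T_R\to R(1)$ given by $\langle t\otimes r,t'\otimes r'\rangle=\langle t,t'\rangle r\bar r'$.

\begin{proposition} \label{propmatrix} For each $i$ there is a unique $c_i\in H^1(F,T_R)$ which lies in $L_v(R)$ for all $v\notin W$, and whose restriction at each $w_j$ has the form $\delta_{ij}e_j+M_{ij}e_j'$. The matrix $M$ is skew-Hermitian and has entries in $\m$. It is compatible with homomorphisms of coefficient rings, and it does not change when primes with parameter $0$ are removed. The Selmer group of $T\otimes A$ for the conditions $L_v(A)$ is $\{a\in A^n:aM=0\}$.
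\end{proposition}

\noindent{\bf Proof:} First let $A=\Fp$. The classes satisfying the conditions outside $W$ inject into $\bigoplus_iH^1(F_{w_i},E[p])$, by the choice of $W$. By Poitou--Tate duality their image has dimension $n$. So they form exactly the group $\Sel_S(\Fp)$, and the Selmer group with transverse conditions at $W$ is zero. By lemma \ref{local} and induction on the length, the same vanishing holds for every $A$. Poitou--Tate duality now shows that the classes satisfying the conditions outside $W$ map isomorphically to $\bigoplus_i Ae_i$. This gives everything except the symmetry. The sum of the local invariants of $c_i\cup c_j$ is $M_{ij}+\bar M_{ji}$, and this sum vanishes by the reciprocity law. \qed

\begin{remark} \label{principal} Take $R=\Lambda_S/\m^d$ and $Q=\emptyset$. Then $M$ is a presentation matrix of $X_S/\m^dX_S$. As $d$ is arbitrary, the Artin--Rees lemma shows that $\Fitt(X_S)$ is principal for neutral $S$.
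\end{remark}

\section{Deformation of the Selmer matrix}

In this section $R$ is a coefficient ring with $\m^d=0$. We are given a full datum over $R$ with matrix $M$, an element $f\in\m$ with $\bar f=-f$, and a Hermitian matrix $H$. When we add primes to a datum, we allow the $u_i$ to change.

\subsection{First order}

\begin{proposition} \label{first} Let $(\gamma,g)$ be a type. By adding at most $|M_n(R)|$ primes of this type, all with parameter $f$, we can obtain a datum whose matrix is congruent to $M+fH$ modulo $f^2$. The same is true over $R[Y]/(Y^2)$, with $Y$ in place of $f$.
\end{proposition}

\noindent{\bf Proof:} The first statement follows from the second by working over $R[Y]/\m^d$ and sending $Y$ to $f$. Put $P=g+g^{-1}-\tr\gamma$ and $\Psi=\gamma^{-1}-g^{-1}$. A prime with parameter $Y$ has $\delta=1+PY/2$. It changes $M$ to $M+YM'$ for some $M'$. The contributions of several primes add up, as one sees by giving them separate variables. Let $\mathcal{E}$ be the group of matrices $(P(k_i-k_j)M_{ij})$ with $k_i\in\Z$. Multiplying the $u_i$ by powers of $\delta$ changes $M'$ by any element of $\mathcal{E}$. So it suffices to show that $\mathcal{E}$ and the contributions of single primes generate a group which contains all Hermitian matrices. \\

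\noindent{\bf Step 1.} We compute the contribution of one prime. Fix cocycles representing the $c_i$. Choose $2$-cocycles $\beta_i$ with values in $\mu_{p^{3d}}$ as follows: $\beta_1=0$, and for $i>1$ the invariants of $\beta_i$ are $1$ at $w_i$, $-1$ at $w_1$ and $0$ elsewhere. By the Hasse principle there are cochains $\kappa_{ij}$ with values in $R(1)$ such that
\begin{equation} \label{kappa}
c_i\cup c_j=M_{ij}(\beta_j-\beta_i)+\partial\kappa_{ij}.
\end{equation}
For $\sigma$ as in lemma \ref{cheb}(1) put
\[
\Theta(\sigma)_{ij}=\langle\Psi c_i(\sigma),c_j(\sigma)\rangle-P\kappa_{ij}(\sigma).
\]
Apply lemma \ref{cheb}(3) to $\sigma$. We take $F'$ so large that $\rho$ modulo $p^{3d}$, $\varphi$, the old $\psi_q$ and all the above cochains factor through it. We take $S'$ to contain $S\cup W\cup Q$ and the primes ramified in $F'$. We obtain a prime $q$ of type $(\gamma,g)$ and a character $\psi=\psi_q$, which can be added to the datum. We claim that
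\begin{equation} \label{formula}
M'\equiv\pm\tfrac12\Theta(\sigma)\pmod{\mathcal{E}}.
\end{equation}

Represent the new classes by cocycles $c_i+Yc_i'$. Then $\partial c_i'=-\frac P2\psi\cup c_i$. Since $H^3(F,\mu_{p^{3d}})=0$, we can write $\psi\cup\beta_i=\partial\epsilon_i$. By (\ref{kappa}),
\[
c_i'\cup c_j-\tfrac P2\psi\cup\kappa_{ij}+\tfrac P2M_{ij}(\epsilon_j-\epsilon_i)
\]
is a global $2$-cocycle. For $v\notin W$ choose local cochains $b_{i,v}$ with $\partial b_{i,v}=\beta_i$, unramified when $v\notin S'$. For $v\in W$ put $b_{i,v}=0$, and recall that $\psi$ vanishes at $v$. In either case $\epsilon_i+\psi\cup b_{i,v}$ is a local cocycle. Let $k_i$ be the sum over $v$ of its invariants, almost all of which are zero. The reciprocity law gives
\[
\sum_v\inv_v(z_v)=\tfrac P2M_{ij}(k_i-k_j),\qquad z_v=c_i'\cup c_j-\tfrac P2\psi\cup\big(\kappa_{ij}+M_{ij}(b_{j,v}-b_{i,v})\big).
\]

For $v\notin S'\cup\{q\}$ the cocycle $z_v$ is unramified and has invariant zero. For $v\in S'$ we have $\psi=0$ locally, so $c_i'$ is a local cocycle and $z_v=c_i'\cup c_j$. If moreover $v\notin W$, both factors lie in $L_v(R)$ and the invariant is zero. At $w_k$ the class of $c_i'$ is $M'_{ik}e_k'$, so the primes of $W$ contribute $M'_{ij}$ in total. At $q$ we have $c_j(\tau_q)=0$, and the local condition says that $c_i'(\tau_q)=\frac12\Psi c_i(\sigma_q)$. By (\ref{inv}),
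\[
\inv_q(z_q)=\pm\tfrac12\Big(\Theta(\sigma)_{ij}-PM_{ij}\big(b_{j,q}(\sigma_q)-b_{i,q}(\sigma_q)\big)\Big).
\]
This proves (\ref{formula}). \\

\noindent{\bf Step 2.} We may multiply $\sigma$ by elements $s,s'\in\cH_0$. Put $a_i=c_i(s)$ and $a_i'=c_i(s')$. By lemma \ref{cheb}(2) these can be arbitrary elements of $T_R$. We have $c_i(s\sigma)=a_i+c_i(\sigma)$. By (\ref{kappa}) we also have
\[
\kappa_{ij}(s\sigma)=\kappa_{ij}(s)+\kappa_{ij}(\sigma)-\langle a_i,c_j(\sigma)\rangle+M_{ij}(\beta_j-\beta_i)(s,\sigma).
\]
It follows that $\Theta(ss'\sigma)-\Theta(s\sigma)-\Theta(s'\sigma)+\Theta(\sigma)$ is congruent modulo $\mathcal{E}$ to the matrix with entries
\[
\langle\Psi a_i',a_j\rangle+\langle(\Psi+P)a_i,a_j'\rangle .
\]
Now $\Psi+P=g-\gamma=-\Psi^\dagger$, and the pairing is skew-Hermitian. So this matrix is $Z+Z^*$, where $Z_{ij}=\langle\Psi a_i',a_j\rangle$. As $\Psi$ is not zero modulo $\m$, we can make $Z$ any matrix with a single non-zero entry. The resulting matrices $Z+Z^*$ generate all Hermitian matrices. \qed

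\subsection{Higher order} We have no control over the terms of higher order in $f$. For the neutral type we can make them cancel.

\begin{proposition} \label{higher} By adding primes of type $(-1,1)$, all with parameter $f$, we can obtain a datum with matrix $M+fH$.
\end{proposition}

\noindent{\bf Proof:} We show by induction on $k$, for all rings and full data at once, that this can be done modulo $f^{k+1}$. The case $k=1$ is proposition \ref{first}. Let $k\geq2$. After applying the case $k-1$, it remains to add a given skew-Hermitian matrix $f^kZ$ modulo $f^{k+1}$. By averaging we may assume that $Z^*=(-1)^{k-1}Z$.

Adjoin variables $X_1,Y_1,\dots,X_L,Y_L$ one at a time. We work modulo the $d$-th power of the maximal ideal and modulo all monomials of degree $k+1$. After adjoining a variable, add one prime of type $(-1,1)$ with this variable as parameter. Since $P=4$, the datum is then full over the enlarged ring, and its matrix has changed by the variable times a Hermitian matrix. So the case $k-1$ applies. Using it, we arrange that the primes with parameter $X_j$ together change the matrix by $X_j^kA_j$, and that those with parameter $Y_j$ change it by
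\[
Y_jX_j^{k-1}Z+Y_j^kB_j .
\]
Here $A_j$ and $B_j$ are unknown, but they can be taken in $M_n(R)$.

If $L$ is large, then $2p^d-1$ indices $j$ have the same pair $(A_j,B_j)=(A,B)$. Specialise $(X_j,Y_j)$ to $(f,f)$ for one of them, to $(f,0)$ for $p^d-1$ of them, and to $(0,f)$ for the remaining $p^d-1$. Send all other variables to $0$, and remove the new primes whose parameter was sent to $0$. Modulo $f^{k+1}$ the total change is $f^kZ+p^df^k(A+B)=f^kZ$. \qed

\section{The main result}

\subsection{The elements $\theta_S$} Choose an invariant differential $\omega$ on $E$ which is minimal above $p$, and put $\Omega_E=|d_F|^{-1/2}\prod_{v\mid\infty}\int_{E(F_v)}|\omega|_v$. For a character $\chi$ of $\cG_S$ of finite order and conductor $\mathfrak{f}_\chi$, put
\[
\lambda_S(\chi)=(\mathrm{N}\mathfrak{f}_\chi)^{1/2}\,L^S(E,\chi,1)/\Omega_E .
\]
Here $L^S$ omits the Euler factors at the primes of $S$ not above $p$. We call $E$ \emph{modular} if it corresponds at every place to a cuspidal automorphic representation $\pi$ of $PGL_2(\mathbb{A}_F)$ of weight two. The next proposition is the usual construction of $p$-adic $L$-functions by modular symbols (Manin \cite{Manin} and Haran \cite{Haran}; see also \cite{BW, BG}). We give the test vectors, since we need the exact Euler relation.

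\begin{proposition} \label{symbols} If $E$ is modular, its $p$-adic $L$-functions, normalised by a suitable period, form an Euler system $(\theta_S)$ of rank zero. There is a constant $c(F)$ such that, for all $S$ and $\chi$,
\[
\ord\chi(\theta_S)=\ord\lambda_S(\chi)+c(F).
\]
\end{proposition}

\noindent{\bf Proof:} Use Kirillov models for additive characters $\mathbf{e}_v$ of conductor $O_v$, and give $O_v^\times$ volume $1$. Let $\mathcal{K}$ be the $\Zp$-span of the translates of the new vector by the finite adelic group. A multiple of the newform defines an integral class with compact support in degree $r_1+r_2$, and translates of an integral class are integral. Integrating them over the cycles of the diagonal torus gives the following statement. There is a period $\Omega_\pi\neq0$ such that, for every $k=\otimes k_v\in\mathcal{K}$ fixed by an open subgroup $V=\prod V_v$ of $\prod O_v^\times$, the function
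\[
\chi\mapsto\frac{L(E,\chi,1)}{\Omega_\pi}\prod_v\frac{\int k_v(t)\chi_v(t)\,d^\times t}{\mathrm{vol}(V_v)\,L_v(E,\chi,1)}
\]
comes from the group ring over $\Zp$ of the $p$-part of the ray class group of level $V$.

For $v\notin S$ take the new vector. For $v\in S$ with $v\nmid p$ take $k_v(t)=-\mathbf{e}_v(t/\varpi_v)1_{O_v^\times}(t)$ and $V_v=1+\varpi_vO_v$. This vector is a $\Z[1/\mathrm{N}v]$-linear combination of translates of the new vector. Its integral divided by $\mathrm{vol}(V_v)$ is a tame Gauss sum. It is a $p$-adic unit, and it equals $1$ if $\chi_v$ is unramified. This gives the Euler relation.

For $v\mid p$ let $\alpha$ be the unit root. The stabilised vector $k_\alpha(t)=(\alpha/\mathrm{N}v)^{v(t)}1_{O_v}(t)$ is integral. Take $k_v(t)=\alpha^{-m}\mathbf{e}_v(t)k_\alpha(\varpi_v^mt)$ and $V_v=1+\varpi_v^mO_v$. The local factor is independent of $m\geq1$ as long as $\chi_v$ is trivial on $V_v$, so we may pass to the limit over $m$. For unramified $\chi_v$ the factor is $(1-\alpha^{-1}\chi_v(\varpi_v))(1-\alpha^{-1}\chi_v(\varpi_v)^{-1})$, a unit by (H2). Otherwise it is a unit times a Gauss sum. This Gauss sum lies in $\Z[\mu_{p^\infty}]$, so it has the same valuation as its complex conjugate. Its valuation is therefore half that of the norm of the conductor. \qed

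\medskip
A multiple of $\theta_S$ by a constant of valuation $-c(F)$ will be called the \emph{$p$-adic $L$-function with N\'eron period}. We do not assume that it is integral.

\subsection{Relation between $\theta_S$ and $\ell_S$} For a finite extension $L/F$, let $\mathrm{BSD}_p(L)$ be the following statement. The order of $L(E/L,s)$ at $s=1$ is the rank of $E(L)$; the $p$-part of the Tate--Shafarevich group is finite; and the formula of Birch and Swinnerton-Dyer for the leading term holds up to a rational number prime to $p$, with this $p$-part in place of the whole group.

\begin{proposition} \label{bsd} Suppose that $E$ is modular and that $\mathrm{BSD}_p(L)$ holds for all cyclic $p$-extensions $L/F$. Then $\ord\chi(\theta_S)=\ell_S(\chi)+c(F)$ for all $S$ and $\chi$.
\end{proposition}

\noindent{\bf Proof:} Let $L$ be the field cut out by $\chi$. Let $C_L$ be the mapping fibre of
\[
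R\Gamma(G_{L,S},T)\to\bigoplus_{w\mid p}R\Gamma(L_w,T_w^-).
\]
Its cohomology lies in degrees $1$ and $2$. By Poitou--Tate duality (see \cite{Nekovar}) we have $H^1(C_L)=E(L)\otimes\Zp$, and there is an exact sequence
\[
0\to\Sel_{p^\infty}(E/L)^\vee\to H^2(C_L)\to\bigoplus_{w\mid S,\ w\nmid p}E(L_w)[p^\infty]^\vee\to0 .
\]
So the torsion-free quotient of $H^2(C_L)$ is $\Hom(E(L),\Zp)$. Let $t_L$ be the order of the torsion subgroup. For $w\nmid p$, the order of $E(L_w)[p^\infty]$ is the $p$-part of the Tamagawa number divided by $L_w(E/L,1)$. Hence $\mathrm{BSD}_p(L)$ says that, up to a $p$-adic unit, the leading term of $L^S(E/L,s)$ is
\begin{equation} \label{lead}
t_L\cdot\Reg(E/L)\cdot\Omega_E^{[L:F]}\cdot(\mathrm{N}\mathfrak{d}_{L/F})^{-1/2}.
\end{equation}
This proves the proposition for $\chi=1$.

Let $\chi\neq1$, let $L'\subset L$ be the subfield of index $p$, and put $O=\Zp[\chi]$. The fibre of the corestriction $C_L\to C_{L'}$ is the corresponding complex $C_\chi$ for $T\otimes O(\chi)$ over $F$. The group $H^1(C_\chi\otimes\Qp/\Zp)$ is dual to $X_S\otimes_\chi O$. Note that $\ord\chi(\theta_S)$ is the same for all faithful characters of $\Gal(L/F)$, since they are conjugate over $\Qp$. If $E(L)$ has larger rank than $E(L')$, both sides of the formula are therefore infinite.

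Suppose that the ranks are equal. The long exact sequence of cohomology gives, up to $p$-adic units,
\[
|X_S\otimes_\chi O|=|H^2(C_\chi)|=\frac{t_L}{t_{L'}}\cdot\frac{[E(L'):N_{L/L'}E(L)]}{[E(L):E(L')]}=\frac{t_L\Reg(E/L)}{t_{L'}\Reg(E/L')}.
\]
The last equality holds because $\langle N_{L/L'}a,b\rangle_{L'}=\langle a,b\rangle_L$ for $a\in E(L)$ and $b\in E(L')$. By (\ref{lead}) and the conductor-discriminant formula, the right hand side has the valuation of $\prod\lambda_S(\chi')$, taken over the faithful characters $\chi'$. Divide the valuations by $[O:\Zp]$ and use proposition \ref{symbols}. \qed

\subsection{Statement of the main theorems} Recall that (H1)--(H3) are in force.

\begin{theorem} \label{thmA} Let $(\theta_S)$ be any Euler system of rank zero for $E$. Suppose that there is a constant $c$ such that
\[
\ord\chi(\theta_S)\geq\ell_S(\chi)-c
\]
for all $S$ and all characters $\chi$ of $\cG_S$ of finite order. Then $\theta_S\in\Fitt_{\Lambda_S}(X_S)$ for every neutral $S$.
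\end{theorem}

\begin{theorem} \label{thmB} Suppose that $E$ is modular and that $\mathrm{BSD}_p(L)$ holds for all cyclic $p$-extensions $L/F$. Let $S$ be neutral and let $\theta_S$ be as in proposition \ref{symbols}. \\
1) We have $\theta_S\in\Fitt_{\Lambda_S}(X_S)$. If $c(F)=0$, then $\theta_S$ generates this ideal. \\
2) Let $\Gamma\cong\Zp^r$, with $r\geq1$, be a quotient of $\cG_S$, and let $\chi:\cG_S\to O^\times$ have finite order. Map $\Lambda_S$ to $O[[\Gamma]]$ by $g\mapsto\chi(g)g$. Then $X_S\otimes_{\Lambda_S}O[[\Gamma]]$ is torsion if and only if the image of $\theta_S$ is not zero. In that case its characteristic ideal is generated by the image of the $p$-adic $L$-function with N\'eron period.
\end{theorem}

Now let $F_\infty/F$ be a Galois extension which contains the cyclotomic $\Zp$-extension and is unramified outside a neutral set $S$. Suppose that $\cG=\Gal(F_\infty/F)$ is a pro-$p$, $p$-adic Lie group of dimension one. Let $\mathcal{S}\subset\Lambda(\cG)=\Zp[[\cG]]$ be the Ore set of \cite{CFKSV}. Fix a central open subgroup $Z\cong\Zp$. For each subgroup $U\supset Z$, let $F_U$ be its fixed field. The norm followed by the projection gives a map
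\[
N_U:K_1(\Lambda(\cG)_{\mathcal{S}})\to\Lambda(U^{ab})_{\mathcal{S}}^\times .
\]

\begin{theorem} \label{thmC} Suppose that $E$ is modular and that $\mathrm{BSD}_p(L)$ holds whenever $L$ is a cyclic $p$-extension of some $F_U$. Suppose that the dual Selmer group $X$ of $E$ over $F_\infty$ is finitely generated over $\Zp$. Let $\mathcal{L}\in K_1(\Lambda(\cG)_{\mathcal{S}})$ be such that each $N_U(\mathcal{L})$ is, up to a unit of $\Lambda(U^{ab})$, the $p$-adic $L$-function of $E/F_U$ with N\'eron period. Then $X$ has a characteristic element in $K_1(\Lambda(\cG)_{\mathcal{S}})$ which takes the same value as $\mathcal{L}$ at every Artin representation of $\cG$.
\end{theorem}

\subsection{The proof}

\begin{proposition} \label{key} Let $(\theta_S)$ be as in theorem \ref{thmA} and let $S$ be neutral. Let $x_0:\Lambda_S\to O/p^N$ be a continuous homomorphism such that $\Sel_S(O/p^N)$ contains a copy of $O/p^N$. Then $x_0(\theta_S)=0$.
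\end{proposition}

\noindent{\bf Proof:} Let $G$ be the image of $\cG_S$ under $x_0$, and let $\theta$ be the image of $\theta_S$ in $\Zp[G]$. \\

\noindent{\bf Step 1.} We choose an order. Consider the skew-Hermitian $n\times n$ matrices over $\Z/p^N[G]$, with entries in the maximal ideal, whose image under $x_0$ kills a unimodular vector. There are finitely many of them. For each fix a skew-Hermitian lift $M_0$ to $\Zp[G]$, and apply theorem \ref{algebraic} to it. This gives a finite list of orders, together with their elements $f_j$ and matrices $M_1$.

Let $d$ be large in terms of this list and of $c$. Choose $W$ as in section \ref{secmatrix} for the map $\cG_S\to G$. By proposition \ref{propmatrix}, the matrix of the datum over $\Z/p^N[G]$ with $Q=\emptyset$ and $u_i=1$ is on the list. Let $R,\Delta,I,I'$ and $M_1$ be the objects attached to it. They may depend on $d$, but only within the fixed list. In particular we may assume that $\m_R^d\subset I'$ and that $p^d$ kills $\Delta$. Let $\varphi$ be the composite $\cG_S\to G\to\Delta$. \\

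\noindent{\bf Step 2.} We make $\varphi$ surjective without changing anything modulo $I'$. Let $\delta\in\Delta$. Add $L$ primes of type $(-1,1)$, with parameters $Y_1,\dots,Y_L$ in $(R/I')[Y_1,\dots,Y_L]/\m^d$. The entries of the matrix and the image of $\theta_{S\cup Q}$ are represented by polynomials of degree $<d$ in the $Y_j$. Let $L$ be large. By lemma \ref{ramsey} there is a non-empty set of indices with the following property: if we put $Y_j=(\delta-\delta^{-1})/4$ for these indices and $Y_j=0$ for the others, all these polynomials take the same values as at the origin. Move the corresponding primes into $S$, multiply $\varphi$ by their characters $\delta^{\psi_q}$, and discard the other primes. The Euler factors at all these primes are units.

Doing this for every $\delta$, we obtain a neutral set $S'\supset S$ and a homomorphism $\varphi:\cG_{S'}\to\Delta$ which is locally trivial at $W$. The group $\Delta$ is generated by inertia groups at primes not above $p$. The matrix for $\varphi$ over $R/I'$ is still $M_0$, and
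\begin{equation} \label{base}
\varphi(\theta_{S'})\equiv(\text{unit})\cdot\theta\pmod{I'}.
\end{equation}
From now on we use $(S',\varphi)$ in sections \ref{secmatrix} and 4. All data over quotients of $R$ are then full, and the types of the $f_j$ are types in the sense of section \ref{secmatrix}. \\

\noindent{\bf Step 3.} We move the matrix to $M_1$. A skew-Hermitian matrix with entries in $(f_j,\dots,f_s)$ can be written as $\sum_{i\geq j}f_iH_i$, and by averaging we may take the $H_i$ Hermitian. First work over $R/I'$ and apply proposition \ref{first} to $f_1,\dots,f_r$ in turn, each with its own type. By A3 and A2, after the $j$-th application the matrix is congruent to $M_1$ modulo $(f_{j+1},\dots,f_s)$. So we reach $M_1$ modulo $I'$. This uses at most $r|M_n(R/I')|$ primes, \emph{a number which is bounded independently of $d$}.

Now lift the datum to $R/\m^d$, keeping the parameters $f_j$. Apply proposition \ref{higher} to $f_{r+1},\dots,f_s$. We obtain a datum over $R/\m^d$ with matrix $M_1$. Each of its parameters is one of the admissible elements $f_j$, so each $\delta_q$ comes from $\Delta$. Hence its character comes from a homomorphism
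\[
x=\varphi\prod_{q\in Q}\delta_q^{\psi_q}:\cG_{S'\cup Q}\to\Delta .
\]

\noindent{\bf Step 4.} We use the hypothesis. Let $z$ be a point of $R$. Then $\chi=z\circ x$ has finite order, and $O_z=z(R)$ is a cyclotomic discrete valuation ring. Let $\varpi_z$ be a uniformiser. As $\det z(M_1)=0$, proposition \ref{propmatrix} shows that $\Sel_{S'\cup Q}(O_z/\varpi_z^d)$ contains a copy of $O_z/\varpi_z^d$. Therefore
\begin{equation} \label{small}
\ord z(x(\theta_{S'\cup Q}))\geq d\ord(\varpi_z)-c .
\end{equation}

\noindent{\bf Step 5.} We remove the auxiliary primes. Use $\varphi$ and the $\psi_q$ to map $\theta_{S'\cup Q}$ to the group ring of $\Delta\times(\Z/p^{3d})^Q$. Split the group ring of each cyclic factor into $\Zp$ and its augmentation ideal. Since $\psi_q$ is locally trivial at the other primes of $Q$, the Euler factor $\mathcal{P}_q$ at $q$ lies in $\Zp[\Delta]$. By the Euler relation, the component indexed by $J\subset Q$ is divisible by $\prod_{q\notin J}\mathcal{P}_q$. So in $R$ we have
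\[
x(\theta_{S'\cup Q})=\sum_{J\subset Q}t_J\prod_{q\notin J}\mathcal{P}_q\prod_{q\in J}(\delta_q-1),
\]
with $t_J\in R$ and $t_\emptyset=\varphi(\theta_{S'})$. Now $\mathcal{P}_q\equiv g_qP_q$ modulo $p^{3d}$, and $\delta_q-1$ is a unit times $P_qf_q$. Hence
\[
x(\theta_{S'\cup Q})\equiv\big(\varphi(\theta_{S'})+i\big)\prod_{q\in Q}g_qP_q\pmod{p^{3d}R}
\]
for some $i\in I$. Only boundedly many of the $P_q$ are non-units, and these come from a fixed finite set of non-zero divisors. So the valuation of the product at each point $z$ is bounded independently of $d$. By (\ref{small}) we get $\varphi(\theta_{S'})+i\in p^NR\subset I$ when $d$ is large. By (\ref{base}) the image of $\theta$ lies in $I$, and A4 gives $x_0(\theta)=0$. \qed

\medskip
Proposition \ref{key} detects zeros, but not their multiplicities or powers of $p$. To recover these we pass to a generic deformation.

\medskip
\noindent{\bf Proof of theorem \ref{thmA}:} If $n=0$, then $X_S=0$ and there is nothing to prove. As ideals of $\Lambda_S$ are closed, it suffices to treat the image $\theta$ of $\theta_S$ in $\Zp[G]$, for a finite quotient $G$ of $\cG_S$. Let $Y=(Y_{ij})$ be a symmetric $n\times n$ matrix of variables, and put $B=\Zp[G][[Y_{ij}]]$.

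For each $d$ apply proposition \ref{first} over $\Fp$, once for each variable. This gives a datum over $B/\m^d$, with primes of type $(-1,1)$, whose matrix $M_d$ is congruent to $Y$ modulo $\m_{\Zp[G]}$ and terms of degree two. Put $\theta_d=4^{-|Q|}x(\theta_{S\cup Q})\in B/\m^d$. Modulo $\m^d$, the constant term of $\theta_d$ is $\theta$, and the constant term of $\det M_d$ generates the Fitting ideal of $X_S\otimes\Zp[G]$. By compactness a subsequence of the pairs $(M_d,\theta_d)$ converges to a pair $(M_\infty,\theta_\infty)$ over $B$. Put $A=\det M_\infty$. Its constant term generates the Fitting ideal, and that of $\theta_\infty$ is $\theta$. So it suffices to show that $A$ divides $\theta_\infty$.

Let $z:B\to O$ be a continuous homomorphism with $z(A)=0$, and fix $N$. For large $d$ in the subsequence, $z(M_d)$ kills a unimodular vector modulo $p^N$. The set $S\cup Q$ is neutral, so propositions \ref{propmatrix} and \ref{key} give $z(\theta_d)\equiv0$ modulo $p^N$. Hence $z(\theta_\infty)=0$.

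The image of $A$ in $\Fp[[Y_{ij}]]$ has leading form $\det Y$, which is irreducible. In particular $A$ is not a zero divisor modulo $p$, so $B/(A)$ has no $p$-torsion. Moreover $\chi(A)$ is irreducible in $\Zp[\chi][[Y_{ij}]]$ for each character $\chi$ of $G$. Thus $B/(A)[1/p]$ is reduced. It is a Jacobson ring whose residue fields at maximal ideals are finite over $\Qp$. We have seen that $\theta_\infty$ vanishes at all its maximal ideals. Therefore $\theta_\infty\in(A)$. \qed

\medskip
\noindent{\bf Proof of theorem \ref{thmB}:} Theorem \ref{thmA} applies by proposition \ref{bsd}. Let $A$ generate $\Fitt(X_S)$ (remark \ref{principal}) and write $\theta_S=Aw$. By proposition \ref{bsd}, $w$ has valuation $c(F)$ at every character of finite order at which $A$ does not vanish. If $c(F)=0$, then either $A=\theta_S=0$ or $w$ is a unit. This proves 1).

For 2), use the same letters for the images in $O[[\Gamma]]$. If $A=0$, then $\theta_S=0$ and the module is not torsion. Otherwise the module is torsion and $A$ generates its characteristic ideal. In this case $w\neq0$. Write $w=\varpi^\mu w'$ and $A=\varpi^{\mu'}A'$, where $\varpi$ is a uniformiser of $O$ and $w'A'$ is not zero modulo $\varpi$. There is a quotient $\Zp$ of $\Gamma$ on which $w'A'$ remains non-zero modulo $\varpi$. At characters of this quotient of large order, $A$ does not vanish and the valuation of $w'$ tends to $0$. That valuation is constant, so it is $0$. Thus $w'$ is a unit and $\ord(\varpi^\mu)=c(F)$. \qed

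\medskip
\noindent{\bf Proof of theorem \ref{thmC}:} The Selmer complex of $T\otimes\Lambda(\cG)$ is perfect \cite{FK}. Its reduction modulo the radical has cohomology in degrees $1$ and $2$, of equal dimensions. As $\Lambda(\cG)$ is local, the complex is represented by a square matrix. Since $S$ is neutral, the cokernel of this matrix is $X$. By the hypothesis on $X$ the matrix is invertible over $\Lambda(\cG)_{\mathcal{S}}$, and its class $\xi_X$ is a characteristic element of $X$. The element $N_U(\xi_X)$ generates the Fitting ideal over $\Lambda(U^{ab})$ of the dual Selmer group over the fixed field of $[U,U]$.

By solvable base change \cite{Langlands}, $E$ is modular over $F_U$. The proof of theorem \ref{thmB} over $F_U$ shows that $N_U(\mathcal{L}\xi_X^{-1})$ lies in $\Lambda(U^{ab})[1/p]$ and has valuation $0$ at some character. It also lies in $\Lambda(U^{ab})_{\mathcal{S}}$. Inverting $\mathcal{S}$ amounts to localising $\Lambda(Z)$ at $(p)$ \cite[lemma 1]{Kakde10}, so the intersection of these two rings is $\Lambda(U^{ab})$. Hence $N_U(\mathcal{L}\xi_X^{-1})\in\Lambda(U^{ab})^\times$ for all $U$.

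Kakde's theorem (\cite[\S5]{Kakde13}; see also \cite{Kakde10, SV}) says that a tuple which lies both in the image of $(N_U)_U$ and in $\prod_U\Lambda(U^{ab})^\times$ comes from some $\upsilon\in K_1(\Lambda(\cG))$. Then $\upsilon\xi_X$ is a characteristic element of $X$, and $N_U(\upsilon\xi_X)=N_U(\mathcal{L})$ for all $U$. Every irreducible Artin representation of $\cG$ is induced from a character of some $U\supset Z$, so the two elements have the same values. \qed

\end{document}
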